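\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{{\rm id}}
\newtheorem{thm}{THEOREM}
\newtheorem{cor}{COROLLARY}
\newtheorem{mydef}{DEFINITION}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}

\title{\bf Correlation Functions of Dilute Bose Gases:\\ The Three-body Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a three-dimensional Bose gas with non-negative two- and three-body potentials of finite range, hard cores allowed, in the thermodynamic limit and at temperatures comparable to the critical one. We prove that at low density $\rho$, and at all distances up to the order of the particle spacing, every reduced density matrix of the Gibbs state is asymptotically that of the ideal gas multiplied by zero energy scattering solutions. In particular, the three-particle correlation function at atomic distances is $(6\rho^3-9\rho\rho_0^2+4\rho_0^3)\varphi_3^2$ to leading order, as predicted by Kagan, Svistunov and Shlyapnikov. We also prove that a three-body potential raises the free energy per volume by $\frac16 b_3(6\rho^3-9\rho\rho_0^2+4\rho_0^3)+o(\rho^3)$, with or without a pair potential. Here $\rho_0$ is the condensate density of the ideal gas, $\varphi_3$ is the three-particle scattering solution and $b_3$ is the three-body scattering energy.
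\end{abstract}

\section{Introduction}

Experiments on cold atoms measure both the thermodynamic functions of a Bose gas and its short-range correlations. The rigorous theory has dealt mostly with the former. For a pair potential with scattering length $a$, the ground state energy per volume is $4\pi a\rho^2$ to leading order, by Dyson \cite{D} and Lieb--Yngvason \cite{LY}. At temperatures of order $\rho^{2/3}$ the free energy per volume is
\begin{equation}\label{two}
f=f_0+4\pi a(2\rho^2-\rho_0^2)+o(\rho^2),
\end{equation}
where $f_0$ and $\rho_0$ are the free energy and the condensate density of the ideal gas. The lower bound is due to Seiringer \cite{S} and the upper bound to Yin \cite{Y}. Sharper upper bounds are given in \cite{BBCD,BOS}. For three-body potentials the leading term $\frac16b_3\rho^3$ of the ground state energy was found by Nam, Ricaud and Triay \cite{NRT}; see \cite{JV} for hard cores and \cite{V} for combined interactions. We know of no corresponding theorem at positive temperature.

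On the side of correlations, Kagan, Svistunov and Shlyapnikov \cite{KSS} predicted in 1985 that the probability of finding three atoms close together is proportional to
\begin{equation}\label{kss}
6\rho^3-9\rho\rho_0^2+4\rho_0^3 .
\end{equation}
At a given density, three-body recombination should thus be $3!$ times slower in a pure condensate than in a thermal cloud. This effect was observed in \cite{Bu}. Related energy shifts are computed heuristically in \cite{IT}. The law \eqref{kss} cannot be read off from \eqref{two} or its known refinements, because a three-body perturbation changes $f$ only by $O(\rho^3)$.

The available results on the Gibbs state concern other regimes or other quantities. Reduced density matrices were constructed at small fugacity by Ginibre \cite{G}. In the mean-field limit the Gibbs state is known precisely \cite{DNN}, and its local statistics converge to the boson point process \cite{DNR}. In the Gross--Pitaevskii limit the one-particle density matrix is known \cite{DS}. The preprint \cite{O} gives a proof of condensation for dilute hard spheres at sufficiently low temperature.

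In this paper we prove \eqref{kss}, and its analogue for any number of particles, for a fixed interaction in the thermodynamic limit. We also determine the contribution of a three-body potential to the free energy. The temperature may lie below, at or above the critical one.

The main step is the pointwise bound
\[
\gamma^{(m)}(X;Y)\le (C\rho)^m\,m!
\]
on the reduced density matrices. It is of the type proved by Ruelle \cite{R2} for classical gases; see \cite{P} for quantum superstability estimates. We need it uniformly as $\rho\to0$ and at positive chemical potential, where there is no ideal gas to compare with. We obtain it from a maximum principle in which the order $m$ is one of the variables.

With this bound, the Feynman--Kac formula shows that every limit of the Gibbs states is a mixture of ideal gas states with different condensate densities. A variational argument then shows that only one condensate density occurs. That argument needs a sharp upper bound on the free energy. Our trial state is the interacting Gibbs state with a small linear source term, a device going back to Bogoliubov (see \cite{G2}). We estimate it with a Poisson version of Harris' inequality \cite{H} and with the time slicing of \cite{SU,NNSS}.

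\section{Model and Main results}

\subsection{Hamiltonian and Notations}

Let $\Lambda$ be the three-dimensional torus of side $L$. The potentials $v(x_1,x_2)$ and $w(x_1,x_2,x_3)$ are Borel functions with values in $[0,\infty]$. They are symmetric and translation invariant, and they vanish when two of their arguments are more than $R_0$ apart. We identify potentials that agree almost everywhere and assume $(v,w)\neq(0,0)$. On symmetric functions of $X=(x_1,\dots,x_N)$ we set
\begin{equation}\label{ham}
H_N=-\sum_{i}\Delta_i+U(X),\qquad U(X)=\sum_{i<j}v(x_i,x_j)+\sum_{i<j<l}w(x_i,x_j,x_l),
\end{equation}
and $H=\bigoplus_NH_N$ on Fock space. Unbounded potentials are understood as monotone limits of $v\wedge\lambda$ and $w\wedge\lambda$, so the Feynman--Kac formula holds with $e^{-\infty}=0$.

The \emph{leading potential} $V$ and its order $k$ are $V=v$, $k=2$ if $v\neq0$, and $V=w$, $k=3$ otherwise. A translation invariant function of $j$ points is always integrated over $j-1$ of them. Brownian motions have generator $\Delta$.

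\subsection{Gibbs state and free energy}

At inverse temperature $\beta$ and chemical potential $\mu$ let
\[
\Xi=\Tr e^{-\beta(H-\mu N)},\qquad \cP_L(\mu)=\frac{\log\Xi}{\beta|\Lambda|},\qquad f_L=\sup_\mu\,\big(\mu\rho-\cP_L(\mu)\big).
\]
We write $f_L[v,w]$ or $f_L[U]$ to show the interaction. As $L\to\infty$, $f_L$ tends to the usual free energy per volume, by the equivalence of ensembles and of boundary conditions (see \cite{R1} and \cite[Lemma 1]{Y}). When $\Xi<\infty$, the Gibbs state is $\Gamma=\Xi^{-1}e^{-\beta(H-\mu N)}$, and its reduced density matrices are
\[
\gamma^{(m)}(X;Y)=\Tr\,a(Y)^*a(X)\Gamma,\qquad a(X)=a_{x_1}\cdots a_{x_m}.
\]
Formula \eqref{defM} below defines them at every point.

\subsection{The ideal Bose gas}

Let $\rho_c=\zeta(3/2)(4\pi\beta)^{-3/2}$ and $\rho_0=\max\{\rho-\rho_c,0\}$. Define $\mu_0\le0$ and $G$ by
\[
G(x)=\int_{\R^3}\frac{e^{ipx}}{e^{\beta(p^2-\mu_0)}-1}\frac{dp}{(2\pi)^3},\qquad G(0)=\rho-\rho_0 .
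\]
A \emph{matching} $\sigma$ is a bijection between two subsets of $\{1,\dots,m\}$, possibly empty. We write $|\sigma|$ for their size and $G^\sigma(X;Y)=\prod_{i}G(x_i-y_{\sigma(i)})$. The ideal gas in the thermodynamic limit \cite{AW} has the density matrices
\begin{equation}\label{ideal}
\gamma^{(m)}_{\id}(X;Y)=\sum_\sigma\rho_0^{\,m-|\sigma|}\,G^\sigma(X;Y).
\end{equation}
When all points coincide this equals $\cG_m(\rho-\rho_0,\rho_0)$, where
\[
\cG_m(\theta,s)=\sum_{j=0}^m\binom mj^2j!\,\theta^js^{m-j}.
\]
For $m=2$ the value is $2\rho^2-\rho_0^2$, and for $m=3$ it is \eqref{kss}.

\subsection{Scattering solutions}

For $X\in\R^{3m}$ and a Brownian motion $B$ in $\R^{3m}$ started at $X$, put
\[
\varphi_m^T(X)=\E_X\exp\Big(-\int_0^TU(B_t)\,dt\Big),\qquad \varphi_m=\varphi_m^\infty .
\]
The function $\varphi_m$ is the zero energy scattering solution of $m$ particles. It solves $H_m\varphi_m=0$ in $\R^{3m}$ and tends to $1$ when all the particles are far apart. The probability that two particles come within distance $R_0$ after time $T$ is at most $CT^{-1/2}$, so
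\begin{equation}\label{trans}
0\le\varphi_m^T-\varphi_m\le C_mT^{-1/2}.
\end{equation}
For bounded $v$, and for bounded $w$ and arbitrary $v$, we define respectively
\[
b_2(v)=\int v\,\varphi_2,\qquad b_3(w|v)=\int w\,\varphi_3[v,w]\,\varphi_3[v,0].
\]
For unbounded potentials we take the limits along $v\wedge\lambda$ and $w\wedge\lambda$, which exist and are finite by Lemma \ref{scat}. We have $b_2=8\pi a$, and $b_3(w|0)$ is the scattering energy of \cite{NRT}.

\subsection{Main results}

The potentials are fixed. All asymptotic statements refer to the limit
\begin{equation}\label{regime}
\rho\to0,\qquad \lim\rho^{2/3}\beta\in(0,\infty),\qquad L\ge\rho^{-2}.
\end{equation}
No upper bound on $L$ is imposed, so one may let $L\to\infty$ first.

\begin{thm}\label{T1}
For small $\rho$ there is a unique $\mu$ at which the Gibbs state has mean density $\rho$. For this state there is a constant $C$ such that
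\begin{equation}\label{T1a}
0\le\gamma^{(m)}(X;Y)\le(C\rho)^m\,m!\qquad\text{for all }m,X,Y.
\end{equation}
Moreover, for every $m$ and $R$,
\begin{equation}\label{T1b}
\sup_{|X|,|Y|\le R\rho^{-1/3}}\Big|\gamma^{(m)}(X;Y)-\varphi_m(X)\,\varphi_m(Y)\,\gamma^{(m)}_{\id}(X;Y)\Big|=o(\rho^m).
\end{equation}
\end{thm}

Since $G(x)=G(0)+o(\rho)$ for fixed $x$, we obtain the following.

\begin{cor}
Uniformly for $X$ in bounded sets,
\begin{align*}
\gamma^{(2)}(X;X)&=(2\rho^2-\rho_0^2)\,\varphi_2(X)^2+o(\rho^2),\\
\gamma^{(3)}(X;X)&=(6\rho^3-9\rho\rho_0^2+4\rho_0^3)\,\varphi_3(X)^2+o(\rho^3).
\end{align*}
\end{cor}

\begin{thm}\label{T2}
We have
\begin{equation}\label{T2a}
f_L[v,w]-f_L[v,0]=\tfrac16\,b_3(w|v)\,(6\rho^3-9\rho\rho_0^2+4\rho_0^3)+o(\rho^3).
\end{equation}
If $v=0$, then $f_L[v,0]$ may be replaced by $f_0$. If $v\ne0$, then \eqref{two} holds for $f_L[v,w]$.
\end{thm}

The proofs use compactness and give no rate of convergence. Also, \eqref{T1b} concerns distances of order at most $\rho^{-1/3}$. It neither uses nor asserts off-diagonal long-range order.

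\section{Basic strategy}

\subsection{Rescaling}

From now on we measure lengths in units of $\sqrt\beta$ and put $\eps=\beta^{-1/2}$. The temperature becomes $1$ and the potentials become $v_\eps=\eps^{-2}v(\cdot/\eps)$ and $w_\eps=\eps^{-2}w(\cdot/\eps)$. The density becomes $\varrho=\rho\beta^{3/2}$, which tends to some $\varrho_*\in(0,\infty)$. The side of the torus, still called $L$, is at least $\eps^{-4}$. We set
\[
\delta=\eps^{3k-5},\qquad z=e^\mu,\qquad \theta_*=\min\{\varrho_*,\varrho_c\},\qquad s_*=\varrho_*-\theta_*,
\]
where $\varrho_c=\zeta(3/2)(4\pi)^{-3/2}$. Note that $L\ge1/\delta$. A term $\rho^j$ in the free energy becomes $\eps^{3j-5}\varrho^j$.

Let $\kappa_t$ be the heat kernel of $\Lambda$. It satisfies
\begin{equation}\label{heat}
0\le\kappa_t(0)-(4\pi t)^{-3/2}\le CL^{-3}.
\end{equation}
For $\mu\le0$ the ideal gas in infinite volume has pressure $\cP_0(\mu)=\sum_{l\ge1}z^ll^{-1}(4\pi l)^{-3/2}$ and density $\varrho_\id(\mu)=\cP_0'(\mu)$. Its free energy is $f_0=\sup_{\mu\le0}(\mu\varrho-\cP_0(\mu))$. By \eqref{heat}, the ideal gas in $\Lambda$ satisfies
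\begin{equation}\label{fsize}
0\le\cP_L[0](\mu)-\cP_0(\mu)\le o(\delta)\quad\text{for }\mu\le-\delta^2,\qquad f_L[0]=f_0+o(\delta).
\end{equation}

We will need an auxiliary interaction of Widom--Rowlinson type \cite{WR}.

\begin{mydef}
Let $\cF(X)$ be the volume of the union of the unit balls centered at the points of $X$. A \emph{model} is an interaction
\[
U=\sum v_\eps+\sum w_\eps+t\delta\cF,\qquad 0\le t\le1,
\]
with $v,w$ as in Section 2. Its scattering solutions are those of $(v,w)$.
\end{mydef}

Adding a particle increases $\cF$ by at most $4\pi/3$, and this increment decreases when other particles are added.

\subsection{Reduction to three propositions}

\begin{prop}\label{P1}
Fix $K$, $R_0$, $k$ and a nonzero $k$-body potential $V_-\le1$. There are $C$ and $\eps_0$ with the following property. Let $\eps\le\eps_0$, $L\ge\eps^{-4}$ and $\mu\le K\delta$. Then every model whose leading potential has order $k$ and is at least $V_-$ satisfies $\Xi<\infty$ and
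\[
\gamma^{(m)}(X;Y)\le C^m\,m!\qquad\text{for all }m,X,Y.
\]
\end{prop}

Write $b=b_2(v)$ if $k=2$ and $b=b_3(w|0)$ if $k=3$.

\begin{prop}\label{P2}
If $t=0$, then $f_L\le f_0+\delta\big(\frac b{k!}\cG_k(\theta_*,s_*)+o(1)\big)$.
\end{prop}

These two statements locate the chemical potential.

\begin{lem}\label{chem}
There is $K$ such that, for small $\eps$, exactly one $\mu$ gives mean density $\varrho$, and $\mu\le K\delta$. The same $K$ serves for all $t\in[0,1]$ and for all smaller potentials with the same $k$.
\end{lem}

\begin{proof}
Apply Proposition \ref{P2} at the density $\bar\varrho=\max\{\varrho_*,\varrho_c\}+1$, where $f_0=-\cP_0(0)$. Using $\cF\le\frac{4\pi}3N$ we get
\[
\cP_L(K\delta)\ge\cP_0(0)+K\delta\bar\varrho-C\delta,
\]
with $C$ independent of $K$. This bound persists for smaller potentials. By \eqref{fsize}, $\cP_L(-\delta^2)\le\cP_0(0)+o(\delta)$. By convexity, the density at $\mu=K\delta$ is at least $\bar\varrho-C/K-o(1)$, which exceeds $\varrho$ for large $K$. By Proposition \ref{P1} the density is finite and continuous for $\mu\le K\delta$. It is strictly increasing and tends to $0$ as $\mu\to-\infty$.
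\end{proof}

Let $G_*$ be the function $G$ at $\beta=1$ and density $\varrho_*$, so that $G_*(0)=\theta_*$. Put $\gamma_s^{(m)}=\sum_\sigma s^{m-|\sigma|}G_*^\sigma$.

\begin{prop}\label{P3}
Consider the Gibbs states of a model at mean density $\varrho$. Every sequence $\eps\to0$ has a subsequence for which there is a probability measure $\varsigma$ on $[0,\infty)$, with mean $s_*$ and finite moments, such that for each $m$
\begin{equation}\label{P3a}
\gamma^{(m)}(X;Y)-\varphi_m(X/\eps)\varphi_m(Y/\eps)\int\gamma_s^{(m)}(X;Y)\,\varsigma(ds)\to0
\end{equation}
locally uniformly, and
\begin{equation}\label{P3b}
|\Lambda|^{-1}\langle\cF\rangle\to\int F\,d\varsigma,\qquad F(s)=1-\alpha_1e^{-\alpha_2s}.
\end{equation}
Here $\alpha_1,\alpha_2>0$ depend only on $\theta_*$. In addition,
\begin{equation}\label{P3c}
\gamma^{(m)}(X;Y)\le C_m\,\varphi^1_m(X/\eps)\,\varphi^1_m(Y/\eps),
\end{equation}
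where $C_m$ depends only on $m$ and on the constant in Proposition \ref{P1}.
\end{prop}

We also need some facts about scattering. In the next lemma $j\in\{2,3\}$, and if $j=3$ a pair potential $v$ is fixed as a background. For a $j$-body potential $V$ we write $\varphi_V^T$ for $\varphi_j^T$ and $b(V)$ for $b_2(V)$ or $b_3(V|v)$. We put
\[
\Psi_T(V)=\int(\varphi_0^T-\varphi_V^T).
\]

\begin{lem}\label{scat}
\begin{enumerate}
\item If $V_1\le V_2$ are bounded, then $0\le\varphi_{V_1}-\varphi_{V_2}\le C\|V_2-V_1\|_\infty$ and
\[
b(V_2)-b(V_1)=\int(V_2-V_1)\varphi_{V_1}\varphi_{V_2}.
\]
\item For every $V$ we have $b(V)<\infty$ and $\Psi_T(V)/T\to b(V)$ as $T\to\infty$.
\item For every $V$ we have $\sum_{l\ge0}\int\big(V\wedge(l+1)-V\wedge l\big)(\varphi^1_{V\wedge l})^2<\infty$.
\end{enumerate}
\end{lem}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}

Let $U_1\le U_2$, and let $\langle\cdot\rangle_1$ and $\langle\cdot\rangle_2$ be the Gibbs states at mean density $\varrho$. The Gibbs variational principle gives
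\begin{equation}\label{var}
\langle U_2-U_1\rangle_2\le|\Lambda|\big(f_L[U_2]-f_L[U_1]\big)\le\langle U_2-U_1\rangle_1 .
\end{equation}
If $U_2-U_1$ comes from a bounded $j$-body potential $\widetilde V$, then
\begin{equation}\label{expect}
|\Lambda|^{-1}\langle U_2-U_1\rangle=\frac{\eps^{3j-5}}{j!}\int\widetilde V(X)\,\gamma^{(j)}(\eps X;\eps X).
\end{equation}
Let $U$ denote the model with the given potentials and $t=0$.

\medskip\noindent{\it Step 1: a lower bound.} We claim that for all sufficiently small $t\ge0$,
\begin{equation}\label{lower}
f_L[U+t\delta\cF]\ge f_0+\delta\Big(\frac b{k!}\cG_k(\theta_*,s_*)+tF(s_*)-o(1)\Big).
\end{equation}
Fix $\lambda\ge1$ and an integer $n$. Let $U_i$ be the model with the single potential $V_i$ and the parameter $t_i$, where
\begin{align*}
V_i&=\tfrac in(V\wedge1),&t_i&=\tfrac int,&&0\le i\le n,\\
V_i&=V\wedge1+\tfrac{i-n}n(V\wedge\lambda-V\wedge1),&t_i&=t,&&n\le i\le2n.
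\end{align*}
Then $U_0=0$ and $U_{2n}\le U+t\delta\cF$. Pass to a subsequence along which Proposition \ref{P3} holds for $U_1,\dots,U_{2n}$, with measures $\varsigma_i$. By \eqref{var} and \eqref{expect},
\[
f_L[U_i]-f_L[U_{i-1}]\ge\delta\int\big(c_i\cG_k(\theta_*,s)+(t_i-t_{i-1})F(s)\big)\,\varsigma_i(ds)-o(\delta),
\]
where $c_i=\frac1{k!}\int(V_i-V_{i-1})\varphi_{V_i}^2$.

For $i\le n$ we have $nc_i\ge\frac1{k!}\int(V\wedge1)\varphi_{V\wedge1}^2>0$. Also $\partial_s^2\cG_k(\theta_*,s)\ge\min\{2,18\theta_*\}$, and $F''$ is bounded. Hence all the integrands are convex in $s$ when $t$ is below a positive threshold that does not depend on $n$ or $\lambda$. By Jensen's inequality we may replace each $\varsigma_i$ by the point mass at $s_*$.

Now sum over $i$ and use \eqref{fsize}. By Lemma \ref{scat}, $k!\sum_ic_i\to b(V\wedge\lambda)$ as $n\to\infty$. Letting $n\to\infty$ and then $\lambda\to\infty$ proves \eqref{lower}.

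Together with Proposition \ref{P2}, the case $t=0$ proves Theorem \ref{T2} when $v=0$, and it proves \eqref{two} when $v\neq0$.

\medskip\noindent{\it Step 2: the condensate density is not random.} Let $\varsigma$ be any measure given by Proposition \ref{P3} for the model $U$, and fix a small $t>0$. By \eqref{var},
\[
f_L[U+t\delta\cF]\le f_L[U]+t\delta\,|\Lambda|^{-1}\langle\cF\rangle .
\]
Inserting \eqref{lower}, Proposition \ref{P2} and \eqref{P3b}, we find $\int F\,d\varsigma\ge F(s_*)$. Since $F$ is strictly concave and $\varsigma$ has mean $s_*$, $\varsigma$ is the point mass at $s_*$. Thus \eqref{P3a} holds along the whole sequence with this $\varsigma$. The function $G$ depends continuously on $\varrho$ in the supremum norm, so this is \eqref{T1b}. The rest of Theorem \ref{T1} is Lemma \ref{chem} and Proposition \ref{P1}.

\medskip\noindent{\it Step 3: the three-body shift when $v\ne0$.} Suppose first that $w$ is bounded. Apply both inequalities in \eqref{var} to the successive pairs of potentials $(v,\frac inw)$, $0\le i\le n$. Evaluate the expectations by \eqref{expect} and Theorem \ref{T1} with $m=3$. By Lemma \ref{scat}, the two resulting Riemann sums tend to $b_3(w|v)$ as $n\to\infty$. This gives \eqref{T2a}.

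For general $w$, the constants in Lemma \ref{chem} and Proposition \ref{P1} are uniform over the pairs $(v,w\wedge l)$. At fixed $\eps$ and $L$ the pressures of these pairs decrease to that of $(v,w)$ for $\mu\le K\delta$. Hence $f_L[v,w\wedge l]$ increases to $f_L[v,w]$. For integer $\lambda$, \eqref{var} and \eqref{P3c} now give
\[
0\le f_L[v,w]-f_L[v,w\wedge\lambda]\le C\eps^4\sum_{l\ge\lambda}\int\big(w\wedge(l+1)-w\wedge l\big)(\varphi^1_{w\wedge l})^2 .
\]
The sum tends to $0$ as $\lambda\to\infty$ by Lemma \ref{scat}. This completes the proof. \qed

\medskip
The remaining sections are arranged as follows. Section 4 sets up the path representation. Propositions \ref{P1}, \ref{P2} and \ref{P3} are proved in Sections 5, 6 and 7. Lemma \ref{scat} is proved in the Appendix.

\section{The path representation}

We use the Feynman--Kac representation of the Bose gas \cite{G}. A \emph{leg} is a continuous path $[0,1]\to\Lambda$. Let $W_{x,y}$ be the Brownian bridge measure on legs from $x$ to $y$, with total mass $\kappa_1(x-y)$. Then $\mathbb P_x=\int dy\,W_{x,y}$ is the law of Brownian motion.

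For a finite family $\omega$ of legs put $\cU(\omega)=\int_0^1U(\omega(s))ds$. For a second family $\omega'$ write
\[
\cU(\omega'\cup\omega)=\cU(\omega)+\cU(\omega'|\omega).
\]
Here $\cU(\omega'|\omega)\ge0$ consists of the potential terms that involve $\omega'$, together with the increment of the remaining part of $U$.

\begin{mydef}
For $X,Y\in\Lambda^l$ define a measure on finite families of legs by
\begin{equation}\label{defM}
\M_{X,Y}[\Phi]=\frac1\Xi\sum_{n\ge0}\frac{z^{l+n}}{n!}\int_{\Lambda^n}dZ\sum_{\pi\in S_{l+n}}\int W_{(X,Z),\pi(Y,Z)}(d\omega)\,e^{-\cU(\omega)}\Phi(\omega).
\end{equation}
We call the points of $X$ \emph{sources}, those of $Y$ \emph{sinks} and those of $Z$ \emph{junctions}.
\end{mydef}

The total mass of $\M_{X,Y}$ is $\gamma^{(l)}(X;Y)$. We put $M_l=\sup_{X,Y}\gamma^{(l)}(X;Y)$, with $M_0=1$. Cutting the legs at time $1/2$ shows that, at every point,
\begin{equation}\label{gram}
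\gamma^{(l)}(X;Y)=\big\langle a(Y)\Gamma^{1/2},a(X)\Gamma^{1/2}\big\rangle
\end{equation}
in the Hilbert--Schmidt inner product.

We will often delete a leg $\omega_0$ from \eqref{defM}. This produces the factor $z\,W(d\omega_0)\,e^{-\cU(\omega_0|\cdot)}$ and leaves a measure of the same form. If $\omega_0$ ends at a junction, that point becomes a source. If it starts at a junction, that point becomes a sink. A junction at which it both starts and ends disappears, and so does a source or sink of $\omega_0$. The number of ways of choosing the junctions turns $1/n!$ into the correct new factorial. For example, deleting the leg that starts at the source $x$ gives
\begin{align}\label{delete}
\gamma^{(l)}(x,X';Y)={}&z\int dq\int W_{x,q}(d\omega_0)\,\M_{(q,X'),Y}\big[e^{-\cU(\omega_0|\cdot)}\big]\\
&+z\sum_{i=1}^l\int W_{x,y_i}(d\omega_0)\,\M_{X',Y\setminus y_i}\big[e^{-\cU(\omega_0|\cdot)}\big].\nonumber
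\end{align}

Two paths \emph{meet} if their distance is at most $R_0\eps$ at some time. Let $\chi_\eps(x)$ be the probability that two independent Brownian motions with initial difference $x$ meet before time $1/2$. After meeting, they stay within distance $2R_0\eps$ for a time $\eps^2$ with probability at least $c>0$. The expected time spent at such a distance before time $1$, integrated over $x$, is $C\eps^3$. Therefore
\begin{equation}\label{chi}
\int_\Lambda\chi_\eps(x)\,dx\le C\eps .
\end{equation}

\begin{lem}\label{meet}
Let $z\le2$ and $X,Y\in\Lambda^l$. Then
\begin{align*}
\int W_{x,y}(d\omega_0)\,&\M_{X,Y}[\omega_0\text{ meets a leg}]\le C\eps\big(M_{l+1}+(l+1)M_l\big)\\
&+C(M_l+lM_{l-1})\sum_{i=1}^l\big(\chi_\eps(x-x_i)+\chi_\eps(y-y_i)\big).
\end{align*}
\end{lem}

\begin{proof}
Delete one leg and bound $e^{-\cU(\cdot|\cdot)}$ by $1$. The intensity measure of the legs under $\M_{X,Y}$ is then at most $z$ times
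\begin{align*}
M_{l+1}\int dp\,\mathbb P_p+M_l\Big(\int dp\,W_{p,p}+\sum_i\mathbb P_{x_i}+\sum_i\int dp\,W_{p,y_i}\Big)+M_{l-1}\sum_{i,j}W_{x_i,y_j}.
\end{align*}
On the time interval $[0,1/2]$ we have $W_{p,q}\le C\,\mathbb P_p$. We use this for $\omega_0$ as well. The definition of $\chi_\eps$ and \eqref{chi} then bound the meetings before time $1/2$. The later meetings are bounded by time reversal.
\end{proof}

\section{Proof of Proposition \ref{P1}}

We add the term $\eta N^2$ to $U$, where $0<\eta\le\delta$. Section 4 applies unchanged. By \eqref{defM}, each $M_l$ is now finite and $M_l\to0$ as $l\to\infty$. It suffices to prove the bound uniformly in $\eta$. Indeed, the case $m=1$ gives $\partial_\mu\log\Xi\le C|\Lambda|$, and at $\mu=-1$ the function $\Xi$ is bounded by its ideal gas value. So $\Xi$ stays bounded as $\eta\to0$, and monotone convergence finishes the proof.

For an integer $n$ let $\lambda_m=\prod_{i=1}^mn(n+i)$, so that $\lambda_m\le(n(n+1))^mm!$. Suppose that the uniform bound fails. Then for each $n$ there are admissible data with $\eps\le1/n$ and $\sup_mM_m/\lambda_m>1$. Choose $m\ge1$ at which this supremum is attained, and put $r=n(n+m)$. For fixed $j$,
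\begin{equation}\label{geom}
M_{m-1}\le M_m/r,\qquad M_{m+j}\le(1+o(1))\,r^jM_m,\qquad m/r\le1/n .
\end{equation}
In this section $o(1)$ refers to $n\to\infty$, and $c,C$ do not depend on $n$.

The number $r$ plays the role of a large local density. We will find a point at which the leg leaving a source loses a fraction at most $C\delta$ of its weight through the interaction. We then show that the surrounding particles cause a larger loss.

\subsection{The maximum principle}

Define the \emph{loss}
\[
\mathcal D(x,X';Y)=\int dq\int W_{x,q}(d\omega_0)\,\M_{(q,X'),Y}\big[1-e^{-\cU(\omega_0|\cdot)}\big]\ge0 .
\]
By \eqref{delete},
\begin{equation}\label{sub}
z^{-1}\gamma^{(l)}(x,X';Y)+\mathcal D(x,X';Y)\le e^{\Delta_x}\gamma^{(l)}(x,X';Y)+M_{l-1}\sum_i\kappa_1(x-y_i).
\end{equation}
Choose $x_0,X',Y$ with $\gamma^{(m)}(x_0,X';Y)\ge(1-1/n)M_m$, and set
\[
h(x)=\gamma^{(m)}(x,X';Y)/M_m,\qquad d(x)=\mathcal D(x,X';Y)/M_m .
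\]
Since $0\le h\le1$ and $z\le e^{K\delta}$, \eqref{sub} at $x_0$ shows that $z\to1$. Taking $K\ge0$, it also gives
\[
h+d\le e^\Delta h+K\delta+r^{-1}\sum_i\kappa_1(\cdot-y_i).
\]
We iterate this at most $J=\lceil1/(n\delta)\rceil$ times. We have $J\delta\le2/n$, and $\sum_{j\le J}\kappa_j(0)\le C$ by \eqref{heat}. Hence
\[
\big(e^{j\Delta}(1-h)\big)(x_0)+\sum_{i<j}(e^{i\Delta}d)(x_0)\le C/n,\qquad 0\le j\le J .
\]
It follows that $J^{-1}\sum_{j<J}e^{j\Delta}\big(n(1-h)+d/\delta\big)(x_0)\le C$. This is an average of a non-negative function. So there is a point, which we take as the origin, at which
\begin{equation}\label{point}
h(0)\ge1-C/n,\qquad d(0)\le C\delta .
\end{equation}
By \eqref{sub} we also have $(e^\Delta h)(0)\to1$.

\subsection{The higher density matrices are nearly maximal}

For a tuple $Z$ of length $m+j$ let
\[
e(Z)=(r^jM_m)^{-1/2}a(Z)\Gamma^{1/2}.
\]
By \eqref{gram} and \eqref{geom}, $\|e(Z)\|\le1+o(1)$ for each fixed $j\ge-1$.

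\begin{lem}\label{sat}
For each $j\ge0$ there is a vector $e_j$ with $\|e_j\|\to1$ such that
\[
\|e(Y,P)-e_j\|\to0\qquad\text{and}\qquad\|e(q_0,X',Q)-e_j\|\to0
\]
locally in Lebesgue measure, in the variables $P\in\R^{3j}$ and $(q_0,Q)\in\R^{3+3j}$ respectively.
\end{lem}

\begin{proof}
Let $A=r^{-1/2}\int\kappa_1(q)a_q\,dq$, $\psi=e(Y)$ and $\xi=e(X')$. The vectors $A^j\psi$ and $A^{j+1}\xi$ are the averages of $e(Y,P)$ and $e(q_0,X',Q)$ with weight $\kappa_1$ in each variable. Their norms are therefore at most $1+o(1)$. Also $[A,A^*]=\kappa_2(0)/r\to0$. So any fixed polynomial in $A,A^*$ maps $\psi$ and $\xi$ to bounded vectors, and reordering its factors costs $o(1)$.

We have $\langle\psi,A\xi\rangle=(e^\Delta h)(0)\to1$, and hence $\|A\xi\|\to1$. Consequently
\[
\|(A^*A-1)\xi\|^2=\|A^2\xi\|^2-2\|A\xi\|^2+\|\xi\|^2+o(1)\le o(1).
\]
It follows that
\[
\langle A^j\psi,A^{j+1}\xi\rangle=\langle\psi,A(A^*A)^j\xi\rangle+o(1)=\langle\psi,A\xi\rangle+o(1)\to1 .
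\]
Thus $e_j=A^j\psi$ satisfies $\|e_j\|\to1$ and $\|e_j-A^{j+1}\xi\|\to0$. If an average of vectors of norm at most $1+o(1)$ has norm tending to $1$, then their variance tends to $0$. This proves the lemma.
\end{proof}

Let $D$ and $D'$ be the unit balls centered at $(2,0,0)$ and $(-2,0,0)$. Define finite measures on legs by
\[
\fn_0=\int_{D'}dq\,W_{0,q},\qquad \fn=\int_Ddp\int_{D'}dq\,W_{p,q}.
\]
Below, $\omega_0$ is integrated against $\fn_0$ and ends at $q_0$. For $i\ge1$, $\omega_i$ is integrated against $\fn$ and goes from $p_i$ to $q_i$. An integral sign without a measure refers to these integrations. With $P=(p_1,\dots,p_j)$ and $Q=(q_1,\dots,q_j)$, put
\[
\M_j=(r^jM_m)^{-1}\M_{(q_0,X',Q),(Y,P)} .
\]
This measure depends on $\omega_0,\dots,\omega_j$ only through their end points, and its mass is at most $1+o(1)$. We claim that
\begin{equation}\label{survive}
\int\big|\M_j[1]-1\big|\to0,\qquad \int\M_j\big[1-e^{-\cU(\omega_i|\cdot)}\big]\to0\quad(1\le i\le j).
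\end{equation}
The first statement follows from Lemma \ref{sat} and \eqref{gram}. For the second, integrate over $\omega_i$ and over all $q_i\in\Lambda$. The result is a normalized loss at the source $p_i$. By \eqref{sub} and \eqref{geom} it is at most
\[
1+o(1)-z^{-1}\big\langle e(Y,P),e(q_0,X',\widetilde Q)\big\rangle,
\]
where $\widetilde Q$ is $Q$ with $q_i$ replaced by $p_i$. This is bounded and tends to $0$ in measure by Lemma \ref{sat}.

Call a leg \emph{eligible} if it goes from a junction in $D$ to a junction in $D'$. Since $D\cap D'=\emptyset$, two eligible legs never share a junction. Deleting $j$ of them therefore gives
\begin{equation}\label{elig}
\M_0\Big[\sum_{\omega_1,\dots,\omega_j}\Phi\Big]=(zr)^j\int\fn(d\omega_1)\cdots\fn(d\omega_j)\,\M_j\big[e^{-\cU(\omega_1,\dots,\omega_j|\cdot)}\Phi\big].
\end{equation}
The sum is over ordered tuples of distinct eligible legs. The function $\Phi\ge0$ may depend on these legs and on the rest of the family. The same formula holds starting from any $\M_i$.

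\subsection{A lower bound on the number of collisions}

Define
\[
\Theta(\omega_0,\dots,\omega_{k-1})=\int_{1/3}^{2/3}(V_-)_\eps\big(\omega_0(s),\dots,\omega_{k-1}(s)\big)\,ds .
\]
Consider any of the bridge measures above, at times $s,s'\in[1/3,2/3]$. The position at time $s$ has a density that is at most $C$, and at least $c$ on the ball $B_6$ of radius $6$ around the origin. The joint density of the positions $y,y'$ at times $s,s'$ is at most $C\kappa_{|s-s'|}(y-y')$. Since $\int_0^1\min\{1,\eps^3s^{-3/2}\}ds\le C\eps^2$, we get
\begin{equation}\label{moments}
\int(\Theta+\Theta^2)\le C\delta,\qquad \int\fn(d\omega_i)\,\Theta\le C\eps\quad(1\le i\le k-1).
\end{equation}
The second bound is uniform in the other legs.

\begin{lem}\label{coll}
Along a subsequence, $I:=\int\Theta\,\M_{k-1}\big[e^{-\cU(\omega_1,\dots,\omega_{k-1}|\cdot)}\big]\ge c\delta$.
\end{lem}

\begin{proof}
Let $k=2$. If $\omega_1$ stays in $B_5$, then $\int W_{0,q_0}(d\omega_0)\Theta\ge c\eps$. The claim follows from \eqref{survive}.

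Let $k=3$, so that $v=0$. Put $u(y)=\int V_-(x,y,0)dx$ and
\[
\Sigma(\omega_1,\omega_2)=\mathbf 1(\omega_2\subset B_5)\,\eps^{-3}\int_{1/3}^{2/3}u\Big(\frac{\omega_1(s)-\omega_2(s)}\eps\Big)ds .
\]
Then $\int W_{0,q_0}(d\omega_0)\Theta\ge c\eps^4\Sigma$. It remains to bound
\[
I'=\int\Sigma\,\M_2\big[e^{-\cU(\omega_1,\omega_2|\cdot)}\big]
\]
from below by a positive constant. The bounds on the bridge densities give, for all end points,
\begin{equation}\label{Sig}
\begin{gathered}
c\,\mathbf 1(\omega_2\subset B_5)\le\int W_{p_1,q_1}(d\omega_1)\Sigma\le C,\\
\int W_{p_2,q_2}(d\omega_2)\Sigma\le C,\qquad\int\Sigma^2\le C/\eps .
\end{gathered}
\end{equation}
After passing to a subsequence, one of the following two cases holds.

\medskip\noindent{\it Case 1: $r\eps\to0$.} If $\omega_2$ meets no leg of the remaining family, then no three-body term contains both $\omega_1$ and $\omega_2$. The increments of $\cF$ are subadditive. So in this event
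\[
\cU(\omega_1,\omega_2|\cdot)\le\cU(\omega_1|\cdot)+\cU(\omega_2|\cdot)+2\eta .
\]
Hence in general
\[
1-e^{-\cU(\omega_1,\omega_2|\cdot)}\le\sum_{i=1}^2\big(1-e^{-\cU(\omega_i|\cdot)}\big)+\mathbf 1(\omega_2\text{ meets a leg})+2\eta .
\]
Each term on the right depends on at most one of the two legs, and we integrate $\Sigma$ over the other one using \eqref{Sig}. The first two terms then contribute $o(1)$ by \eqref{survive}. The third contributes at most $C\eps(r+m)=o(1)$, by Lemma \ref{meet}, \eqref{chi} and \eqref{geom}. Thus $I'=\int\Sigma\,\M_2[1]-o(1)$, which is at least $c$ by \eqref{survive} and \eqref{Sig}.

\medskip\noindent{\it Case 2: $r\eps$ is bounded away from $0$.} Let $S=r^{-1}\sum_{\omega_2}\Sigma(\omega_1,\omega_2)$, where the sum is over the eligible legs under $\M_1$. By \eqref{elig},
\[
zI'=\int\M_1\big[e^{-\cU(\omega_1|\cdot)}S\big].
\]
By \eqref{elig}, \eqref{Sig} and \eqref{survive},
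\[
\int\M_1[S]=z\int\Sigma\,\M_2\big[e^{-\cU(\omega_2|\cdot)}\big]\ge c,\qquad \int\M_1[S^2]\le C+\frac C{r\eps}.
\]
The Cauchy--Schwarz inequality and \eqref{survive} give $\int\M_1[(1-e^{-\cU(\omega_1|\cdot)})S]\to0$. Hence $I'\ge c$.
\end{proof}

\subsection{Conclusion of the proof}

Fix $\vartheta\ge1$. Under $\M_0$, keep each eligible leg independently with probability $\vartheta/r$. Let $T$ be the sum of $\Theta(\omega_0,\cdot)$ over all sets of $k-1$ kept legs. Let $\E$ denote integration over $\fn_0$, $\M_0$ and this random choice. By \eqref{elig} and Lemma \ref{coll},
\[
\E T\ge c\,\vartheta^{k-1}\delta .
\]

Next we bound $\E T^2$ by \eqref{elig} and \eqref{moments}. Pairs of equal sets contribute at most $C\vartheta^{k-1}\delta$. In a pair of different sets, some leg occurs in only one factor, and integrating over it first gains a factor $C\eps$. Therefore
\[
\E T^2\le C\vartheta^{k-1}\delta+C_\vartheta\,\eps\delta .
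\]
The constants $c$ and $C$ do not depend on $\vartheta$.

Since $\cU(\omega_0|\cdot)\ge T$, for every $\alpha\in(0,1]$ we have
\[
d(0)\ge\E\big(1-e^{-\alpha T}\big)\ge\alpha\,\E T-\tfrac12\alpha^2\,\E T^2 .
\]
Choosing $\alpha$ small, independently of $\vartheta$, we obtain $\liminf d(0)/\delta\ge c\,\vartheta^{k-1}$. For large $\vartheta$ this contradicts \eqref{point}. \qed

\section{Proof of Proposition \ref{P2}}

For $\nu>0$ and $\phi\in\R$ let
\[
\widetilde N=\int_\Lambda(a_x-\phi)^*(a_x-\phi)\,dx,\qquad \widetilde\cP(\nu,\phi)=|\Lambda|^{-1}\log\Tr e^{-H-\nu\widetilde N}.
\]
The trial state is the normalized operator $e^{-H-\nu\widetilde N}$, with $\nu$ and $\phi$ to be chosen.

\subsection{The pressure with a source}

The next lemma is a Poisson version of a standard consequence of Harris' inequality.

\begin{lem}\label{harris}
Let $\Pi$ be a Poisson process with finite intensity $\mathfrak m$, and let $h(S)\in[0,1]$ for nonempty finite sets $S$. Then
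\[
\E\prod_{S\subset\Pi}(1-h(S))\ge\exp\Big(-\E\sum_{S\subset\Pi}h(S)\Big).
\]
\end{lem}

\begin{proof}
Call the product $\Phi(\Pi)$. It decreases when points are added. Let $g(u)$ be its expectation at intensity $u\mathfrak m$. Differentiating the series for $g$ and using the Mecke formula \cite{LP}, we get
\begin{align*}
-g'(u)&\le\int\mathfrak m(dx)\,\E_u\Big[\Phi(\Pi)\sum_{S\subset\Pi}h(S\cup x)\Big]\\
&=\sum_{j\ge1}\frac{u^{j-1}}{(j-1)!}\int\mathfrak m^j(dx,dS)\,h(S\cup x)\,\E_u\Phi(\Pi\cup S).
\end{align*}
The last expectation is at most $g(u)$. Integrating over $u\in[0,1]$ gives the claim.
\end{proof}

\begin{lem}\label{source}
Uniformly for $\nu\ge\delta$ and $\phi$ in bounded sets,
\[
-\delta\Big(\frac b{k!}\cG_k\big(\varrho_\id(-\nu),\phi^2\big)+o(1)\Big)\le\widetilde\cP(\nu,\phi)-\cP_0(-\nu)\le o(\delta).
\]
\end{lem}

\begin{proof}
Expand in the terms of $\widetilde N$ that are linear in $a$ and $a^*$, and apply the Feynman--Kac formula between the insertion times. This gives
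\begin{equation}\label{poisson}
\widetilde\cP(\nu,\phi)=\cP_L[0](-\nu)+|\Lambda|^{-1}\log\E\,e^{-\cU(\Pi)} .
\end{equation}
Here $\Pi$ is a Poisson process of paths winding around the time circle $\R/\mathbb Z$, and $\cU(\Pi)$ is the time integral of $U$ evaluated on all their strands. There are two kinds of paths.
\begin{enumerate}
\item Closed loops of integer duration $l$ have intensity $l^{-1}e^{-\nu l}dx$ times the bridge measure from $x$ to $x$.
\item Open paths starting at $(x,t_0)\in\Lambda\times[0,1)$, of duration $\ell>0$, have intensity $\nu^2\phi^2e^{-\nu\ell}\,dx\,dt_0\,d\ell$ times the Brownian law.
\end{enumerate}
The total mass $\nu\phi^2|\Lambda|$ of the open paths cancels the constant in $\nu\widetilde N$. For unbounded potentials, \eqref{poisson} follows by monotone convergence. The upper bound is now immediate from \eqref{fsize}.

For the lower bound we cut time into slices of length $\tau=1/\lceil1/\eps\rceil$. Prolong each open path by independent Brownian pieces until both ends lie on slice boundaries. This can only increase $\cU$. Every path is now a union of \emph{segments}, each of which fills one slice.

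Let $1-h(S)$ be the Boltzmann factor of those terms of $\cU$ that involve exactly the paths in $S$. Lemma \ref{harris} and the inequality $1-e^{-x-y}\le(1-e^{-x})+(1-e^{-y})$ give
\begin{equation}\label{slices}
-\log\E\,e^{-\cU}\le\E\sum_{\rm pairs}\big(1-e^{-\int v_\eps}\big)+\E\sum_{\rm triples}\big(1-e^{-\int w_\eps}\big).
\end{equation}
The sums run over pairs and triples of segments in a common slice.

We compute the $j$-th factorial moment measure of the segments in one slice by the Mecke formula. The $j$ labelled segments are arranged into cycles, which lie on loops, and chains, which lie on open paths. Such arrangements are the matchings $\sigma$ of $\{1,\dots,j\}$. There are $|\sigma|$ links from the end of one segment to the start of the next, and there are $j-|\sigma|$ chains. By \eqref{heat}, each link contributes at most
\[
\sum_{l\ge1}e^{-\nu l}\kappa_{l-\tau}(0)=\varrho_\id(-\nu)+o(1).
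\]
The open paths that cover a given time interval of length $\ell$ have density $\phi^2e^{-\nu\ell}$, and those that enter a given slice have density $\phi^2(1+\nu\tau)$. So each chain contributes an additional factor of at most $\phi^2e^{\nu\tau}$. The moment measure is therefore bounded by
\[
\big(\cG_j(\varrho_\id(-\nu),\phi^2)+o(1)\big)\,dX\,\mathbb P_X ,
\]
where $\mathbb P_X$ is the law of $j$ independent Brownian motions on the slice.

Put $T=\tau/\eps^2$, which tends to infinity. After scaling and summing over the $1/\tau$ slices, the contribution of the $j$-body potential to \eqref{slices} is at most
\[
|\Lambda|\,\frac{\eps^{3j-5}}{j!}\big(\cG_j(\varrho_\id(-\nu),\phi^2)+o(1)\big)\frac{\Psi_T}T ,
\]
with $\Psi_T$ taken without background. Lemma \ref{scat} finishes the proof. If $k=2$, the triples contribute only $O(\eps^4)|\Lambda|$.
\end{proof}

\subsection{Choice of the parameters}

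In the trial state put
\[
\widetilde\varrho=\langle\widetilde N\rangle/|\Lambda|=-\partial_\nu\widetilde\cP,\qquad \bar\phi=|\Lambda|^{-1}\operatorname{Re}\int\langle a_x\rangle\,dx .
\]
The state has density $\varrho'=\widetilde\varrho+2\phi\bar\phi-\phi^2$ and free energy $-\widetilde\cP-\nu\widetilde\varrho$ per volume.

Fix a large number $K_1$ and let $\nu\ge K_1\delta$. The function $\widetilde\cP$ is convex in $\nu$. Comparing its derivative with difference quotients of steps $\sqrt\delta$ and $-K_1\delta/2$, Lemma \ref{source} gives
\begin{equation}\label{rt}
-o(1)\le\widetilde\varrho-\varrho_\id(-\nu)\le C/K_1+o(1).
\end{equation}
The function $\widetilde\cP+\nu\phi^2$ is convex in $\phi$, with derivative $2\nu\bar\phi$. Steps $\pm(\delta/\nu)^{1/2}$ give $|\bar\phi-\phi|\le CK_1^{-1/2}$. Hence
\begin{equation}\label{rp}
\varrho'=\varrho_\id(-\nu)+\phi^2+O(K_1^{-1/2})+o(1).
\end{equation}

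Start at $\phi=0$ with a fixed $\nu$ so large that $\varrho'<\varrho$. Decrease $\nu$ to $K_1\delta$, and then increase $\phi^2$ to $\varrho_*+1$. At the end $\varrho'>\varrho$ by \eqref{rp}. So $\varrho'=\varrho$ at some point of this path, and we choose that point. There, either $\phi=0$ or $\varrho_\id(-\nu)=\varrho_c-o(1)$. In both cases \eqref{rp} gives
\[
\big(\varrho_\id(-\nu),\phi^2\big)=(\theta_*,s_*)+O(K_1^{-1/2})+o(1).
\]
The variational principle and Lemma \ref{source} now yield
\[
f_L\le-\cP_0(-\nu)-\nu\widetilde\varrho+\delta\Big(\frac b{k!}\cG_k(\theta_*,s_*)+CK_1^{-1/2}+o(1)\Big).
\]
If $\phi=0$, then $\widetilde\varrho=\varrho$, and the first two terms add up to at most $f_0$. If $\nu=K_1\delta$, then by \eqref{rt} they add up to at most
\[
-\cP_0(0)+\nu(\varrho_c-\widetilde\varrho)\le f_0+o(\delta).
\]
Letting $K_1\to\infty$ after $\eps\to0$ proves the proposition. \qed

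\section{Proof of Proposition \ref{P3}}

By Lemma \ref{chem} and Proposition \ref{P1}, we have $z\le e^{K\delta}$ and $M_l\le C^ll!$. In this section constants may depend on $m$.

\subsection{Separating the short distances}

Put $\mathcal K_z=z\kappa_1+z^2\kappa_2$, and let $\mathcal T_z$ act by $ze^\Delta$ in every variable. For a matching $\sigma$ let $X_\sigma$ and $Y_\sigma$ be the unmatched points.

\begin{lem}\label{factor}
The bound \eqref{P3c} holds. Moreover, locally uniformly in $X$ and $Y$,
\[
\gamma^{(m)}(X;Y)=\varphi_m(X/\eps)\varphi_m(Y/\eps)\sum_\sigma\mathcal K_z^\sigma(X;Y)\,\big(\mathcal T_z\gamma^{(m-|\sigma|)}\big)(X_\sigma;Y_\sigma)+o(1).
\]
\end{lem}

\begin{proof}
In \eqref{defM}, each source is joined to a sink by a chain of legs. Let $\sigma$ be the matching formed by the chains with one or two legs. Delete the first and the last leg of every chain, and call the deleted family $\omega'$. This gives
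\begin{equation}\label{twosided}
\gamma^{(m)}(X;Y)=\sum_\sigma\int\mathfrak w_\sigma(d\omega')\,\M_{Q,P}\big[e^{-\cU(\omega'|\cdot)}\big].
\end{equation}
The measure $\mathfrak w_\sigma$ is a product with the following factors:
\begin{itemize}
\item $zW_{x_i,y_j}+z^2\int dq\,W_{x_i,q}\otimes W_{q,y_j}$ for each matched pair $(x_i,y_j)$;
\item $z\,dq_i\,W_{x_i,q_i}$ for each unmatched source $x_i$;
\item $z\,dp_j\,W_{p_j,y_j}$ for each unmatched sink $y_j$.
\end{itemize}
The tuples $Q$ and $P$ consist of the points $q_i$ and $p_j$. If $e^{-\cU(\omega'|\cdot)}$ is replaced by $1$, then \eqref{twosided} becomes the sum over $\sigma$ in the statement.

Let $\omega_X$ be the $m$ legs that start in $X$, and $\omega_Y$ the $m$ legs that end in $Y$. To prove \eqref{P3c}, keep only the potential energy of $\omega_X$ during $[0,\eps^2]$ and that of $\omega_Y$ during $[1-\eps^2,1]$. Under $\mathfrak w_\sigma$, these initial pieces and reversed final pieces have a bounded density with respect to independent Brownian motions from $X$ and $Y$. Since $M_{m-|\sigma|}\le C$, the bound follows.

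Now let $X$ and $Y$ lie in a bounded set. Up to an arbitrarily small error we may restrict all the integrated end points to a large fixed ball. Given their end points, the legs of $\omega'$ are independent bridges. Put $\tau=\sqrt\eps$. The following events have weight $o(1)$ in \eqref{twosided}.
\begin{enumerate}
\item A leg of $\omega'$ meets a leg of the remaining family. Here we use Lemma \ref{meet}. Each argument of $\chi_\eps$ is the difference of two distinct points, one of which is an integration variable from $Q$ or $P$. By \eqref{chi} the weight is $O(\eps)$.
\item Two legs of $\omega'$, not both in $\omega_X$, meet during $[0,1/2]$. One of their starting points is integrated, so the weight is again $O(\eps)$.
\item Two legs of $\omega_X$ meet during $[\tau,1/2]$. By the Markov property at time $\tau$ and \eqref{chi}, the weight is $O(\eps\tau^{-3/2})$.
\item The time reversals of events 2 and 3, with $\omega_Y$ in place of $\omega_X$.
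\end{enumerate}
Outside these events, $\cU(\omega'|\cdot)$ equals the potential energy of $\omega_X$ during $[0,\tau]$, plus that of $\omega_Y$ during $[1-\tau,1]$, plus $O(\delta)$.

Consider a normalized bridge from $x$ to $y$. Its initial piece and its reversed final piece have density
\[
\kappa_{1-2\tau}\big(\omega(\tau)-\omega(1-\tau)\big)/\kappa_1(x-y)
\]
with respect to two independent Brownian motions. This density tends to $1$ in $L^1$, uniformly for bounded $x-y$. So, given the end points, the Boltzmann factor has expectation $\varphi_m^T(X/\eps)\varphi_m^T(Y/\eps)+o(1)$, where $T=\tau/\eps^2$. By \eqref{trans} we may replace $T$ by $\infty$.
\end{proof}

\subsection{Identifying the limit}

Extend the kernels periodically to $\R^3$. Pass to a subsequence along which $z\to z_*\le1$ and every $\gamma^{(m)}$ converges weak-$*$ in $L^\infty$, to a limit $\gamma_\infty^{(m)}$. Then $\mathcal T_z\gamma^{(l)}$ converges locally uniformly, because it is equicontinuous. For almost every $X$ we have $\varphi_m(X/\eps)\to1$. Lemma \ref{factor} therefore gives
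\begin{equation}\label{limit}
\gamma_\infty^{(m)}(X;Y)=\sum_\sigma\mathcal K_{z_*}^\sigma(X;Y)\,\big(\mathcal T_{z_*}\gamma_\infty^{(m-|\sigma|)}\big)(X_\sigma;Y_\sigma),
\end{equation}
where $\kappa_t$ now denotes the heat kernel of $\R^3$. We use the right side as the continuous version of $\gamma_\infty^{(m)}$. The same lemma then shows that, locally uniformly,
\begin{equation}\label{conv}
\gamma^{(m)}(X;Y)-\varphi_m(X/\eps)\varphi_m(Y/\eps)\gamma_\infty^{(m)}(X;Y)\to0 .
\end{equation}

Let $g=\sum_{l\ge1}z_*^l\kappa_l$. This function is bounded, tends to $0$ at infinity and satisfies $g=\mathcal K_{z_*}+z_*^2e^{2\Delta}g$. We claim that there are constants $c_l$ with
\begin{equation}\label{wick}
\gamma_\infty^{(m)}=\sum_\sigma c_{m-|\sigma|}\,g^\sigma,\qquad c_0=1,\qquad(1-z_*)c_l=0\ \text{ for }l\ge1 .
\end{equation}
Assume this for all orders below $m$. Expanding $g=\mathcal K_{z_*}+z_*^2e^{2\Delta}g$ in each factor shows that $\sum_{\sigma\ne\emptyset}c_{m-|\sigma|}g^\sigma$ solves \eqref{limit}, viewed as an equation for $\gamma_\infty^{(m)}$. The difference $u$ of the two solutions is bounded and satisfies $u=\mathcal T_{z_*}u$. Iterating gives $\|\nabla u\|_\infty\le Cj^{-1/2}$ for every $j$. So $u$ is a constant $c_m$, and it vanishes if $z_*<1$. This proves \eqref{wick}.

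Taking $m=1$ and $X=Y=0$ in \eqref{conv}, we find $\varrho_*=g(0)+c_1$. Either $c_1=0$ or $z_*=1$, and we will see next that $c_1\ge0$. It follows that $g=G_*$ and $c_1=s_*$.

Let $A_R=\int\kappa_R(x)a_x\,dx$. Since $g$ vanishes at infinity, \eqref{wick} gives
\[
c_m=\lim_{R\to\infty}\lim_{\eps\to0}\big\langle(A_R^*)^mA_R^m\big\rangle .
\]
In this limit $[A_R,A_R^*]\to0$. So along a diagonal sequence, the moments of the non-negative operators $A_R^*A_R$ converge to the numbers $c_m$. Their distributions have a limit point $\varsigma$ on $[0,\infty)$, and $c_m=\int s^m\varsigma(ds)$. With \eqref{conv} and \eqref{wick}, this proves \eqref{P3a}.

\subsection{The auxiliary interaction}

Let $N_B$ be the number of particles in the unit ball $B$. By translation invariance, $|\Lambda|^{-1}\langle\cF\rangle$ is the probability that $N_B\ge1$. By \eqref{P3a}, the factorial moments of $N_B$ converge to $\int_{B^m}\gamma_\infty^{(m)}(X;X)\,dX$. These limits are at most $C^mm!$, so they determine a unique distribution, and $N_B$ converges to it.

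Let $Z$ be the circularly symmetric complex Gaussian field with covariance $G_*$, and let $s$ be independent of $Z$ with law $\varsigma$. By Wick's rule, the limiting distribution is Poisson with the random mean $\int_B|\sqrt s+Z|^2$. Let $G_B\ge0$ be the operator on $L^2(B)$ with kernel $G_*(x-y)$. A Gaussian integration gives, for fixed $s$,
\[
\E\exp\Big(-\int_B|\sqrt s+Z|^2\Big)=\det(1+G_B)^{-1}\exp\big(-s\langle1,(1+G_B)^{-1}1\rangle\big).
\]
This proves \eqref{P3b}. \qed

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{scat}]
The relative coordinates of $j$ particles perform a non-degenerate Brownian motion in $\R^{3(j-1)}$. It is transient, and it is reversible with respect to Lebesgue measure. In these coordinates all $j$-body potentials are supported in a fixed compact set. The expected total time spent in this set is bounded, which gives the bound on $\varphi_{V_1}-\varphi_{V_2}$. The probability of visiting the set before time $1$ is integrable over the starting point. Hence $\Psi_T(V)\le C$ for $T\le1$ and all $V$.

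For bounded $V_1\le V_2$, Duhamel's formula and reversibility give
\begin{equation}\label{duh}
\Psi_T(V_2)-\Psi_T(V_1)=\int_0^Tdt\int(V_2-V_1)\,\varphi_{V_1}^t\,\varphi_{V_2}^{T-t}.
\end{equation}
Divide by $T$ and let $T\to\infty$. The case $V_1=0$ gives statement 2 for bounded potentials. The general case then gives the identity in statement 1.

For unbounded $V$, split $[0,T]$ into unit intervals and a remainder. We use the inequality $\prod x_i-\prod y_i\le\sum(x_i-y_i)$, valid for $0\le y_i\le x_i\le1$, and the invariance of Lebesgue measure. They give
\[
0\le\Psi_T(V)-\Psi_T(V\wedge\lambda)\le T\big(\Psi_1(V)-\Psi_1(V\wedge\lambda)\big)+C .
\]
The difference in parentheses tends to $0$ as $\lambda\to\infty$ by monotone convergence. This proves statement 2.

Finally, take $T=1$, $V_1=V\wedge l$ and $V_2=V\wedge(l+1)$ in \eqref{duh}. For $0\le t\le1$ we have $\varphi_{V_1}^t\ge\varphi^1_{V_1}$ and $\varphi_{V_2}^{1-t}\ge e^{-1}\varphi_{V_1}^1$. Summing over $l$, the series in statement 3 is at most $e\,\Psi_1(V)$.
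\end{proof}

\end{document}
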